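\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{mainthm*}{Non-selection Theorem}

\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\An}{\mathcal{A}}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\ob}{\bar\omega}
\newcommand{\step}[2]{\smallskip\noindent{\bf\emph{Step #1. #2.}}}
\numberwithin{equation}{section}

\title[Non-selection by vanishing viscosity]{Vanishing viscosity is not a selection principle for the two-dimensional Euler equations with Sobolev velocity}
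\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the inviscid limit of the unforced Navier--Stokes equations on the two-dimensional torus and on the plane. We construct an initial vorticity, independent of the viscosity and belonging to $L^p$ for every $p<\infty$, for which this limit does not exist. On every time interval $[0,T]$ the viscous solutions have uncountably many limit points, and each of them is a Lagrangian, energy conserving solution of the Euler equations. Such data can be found arbitrarily close, in $L^p$, to any bounded vorticity. The range of exponents is sharp, because the limit exists for $p=\infty$. The proof follows an instability which passes from the viscous scale to the large scales through a sequence of nested vortices.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to show that the Navier--Stokes equations
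\begin{equation}\label{eq:NS}\tag{NS}
\begin{cases}
\partial_t\omega^\nu+u^\nu\cdot\nabla\omega^\nu=\nu\Delta\omega^\nu,\qquad u^\nu=\nabla^\perp\Delta^{-1}\omega^\nu,\\
\omega^\nu|_{t=0}=\omega_0,
\end{cases}
\end{equation}
posed on $\D=\T^2$ or $\D=\R^2$, need not single out a solution of the Euler equations
\begin{equation}\label{eq:E}\tag{E}
\begin{cases}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\Delta^{-1}\omega,\\
\omega|_{t=0}=\omega_0,
\end{cases}
\end{equation}
as $\nu\downarrow0$. There is no force and no boundary, the datum does not depend on $\nu$, and the velocities are bounded in $W^{1,p}$ for every finite $p$.

\subsection*{Vanishing viscosity for Sobolev vector fields}
For the linear transport equation the selection problem has a positive answer throughout the Sobolev class. Refining a theorem of DiPerna and Lions \cite{DPL}, Bonicatto, Ciampa and Crippa \cite{BCC} proved that, for a divergence-free drift in $L^1_tW^{1,1}_x$ and an integrable datum, the whole viscous family converges to the Lagrangian solution, namely the one carried by the flow. For drifts without Sobolev regularity selection can fail \cite{CCSo,HT}; see also \cite{GGS}.

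The Euler equations with $\omega_0\in L^1\cap L^p$ are the basic nonlinear problem to which this theory applies. If $p=\infty$, the solution is unique \cite{Y} and is the limit of the viscous ones \cite{Ch}. If $1<p<\infty$, convergence is known along subsequences, and the limits are very well behaved: they are renormalized and Lagrangian \cite{CS}, they conserve the energy \cite{CLNS}, and the vorticity converges strongly \cite{CCS,NSW}. This leaves the question of whether the limit depends on the subsequence. Our main result is that it does.

\begin{mainthm*}
Let $\omega^{\rm b}_0\in L^\infty(\D)$ have compact support and zero mean, and let $1\le p<\infty$ and $\delta\in(0,1/4)$. There is a function $\omega_0^\sharp$ with zero mean, supported in $B_\delta$ and smooth away from the origin, with
\begin{equation}\label{eq:size}
\|\omega_0^\sharp\|_{L^p}\le\delta,\qquad |\omega_0^\sharp(x)|\le \exp\big(C\,|\log|x||^{2/3}\big),
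\end{equation}
such that the following holds for
\[
\omega_0:=\omega^{\rm b}_0+\omega_0^\sharp\in\bigcap_{1\le q<\infty}L^q(\D).
\]
For every $T>0$, the velocities $u^\nu$ of the solutions of \eqref{eq:NS} have uncountably many limit points as $\nu\downarrow0$, for the locally uniform convergence on $[0,T]\times\D$. In particular, they do not converge in the sense of distributions.
\end{mainthm*}

Thus the data without an inviscid limit are dense among the vorticities with zero mean in $L^1\cap L^p$, for every $p<\infty$. By the results recalled above, all the limit points are Lagrangian solutions of \eqref{eq:E} which conserve the energy and every $L^q$ norm of the vorticity. None of these properties, therefore, implies uniqueness.

We compare the theorem with the closest results known to us. Vishik \cite{V} proved non-uniqueness in the class of $L^p$ vorticities for the Euler equations with an external force; see also \cite{ABC,CFMS}. Albritton, Colombo and Mescolini \cite{ACM} studied the inviscid limit in that forced setting, and reached non-unique solutions through perturbations of the datum which depend on $\nu$. Lack of selection for the three-dimensional Navier--Stokes equations with $\nu$-dependent forces was obtained in \cite{CCSo}. Without a force, Bru\`e, Colombo and Kumar \cite{BCK} constructed non-unique solutions for $p$ slightly larger than $1$ by convex integration, a method which does not produce them as viscous limits. A scenario for non-uniqueness based on spirals is studied in \cite{BM}. We are not aware of an earlier example of non-selection for \eqref{eq:NS} with a fixed datum and no force.

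\subsection*{A cascade of instabilities}
Up to very small non-radial \emph{seeds}, $\omega_0^\sharp$ is a sum of concentric copies of one unstable annular vortex. The $n$-th copy has amplitude $M^n$ and radius $\ell_n$, with $\ell_{n+1}\ll\ell_n$. We choose $\nu$ so that the $N$-th vortex is almost inviscid while the smaller ones are damped. The seed of the $N$-th vortex grows until that vortex breaks up. Its quadrupole field then triggers the vortex $N-1$, and so on. The times needed for these steps are summable, and the phase of the $N$-th seed survives up to the largest scale. Different viscosities therefore respond to different seeds of the same datum.

The main obstacle is that almost nothing is known about a vortex after it has broken up. However, to leading order the next vortex only feels one value of the \emph{Laplace transform} of the quadrupole moment along the unstable orbit. This transform is analytic and not identically zero, so the value is non-zero for all but countably many $M$. The errors made in the phase at each step need not be summable, and we deal with them by a winding number argument.

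The idea that uncertainty may travel from infinitely small scales in finite time is due to Lorenz \cite{Lo}. It was developed for shell models in \cite{Ma}, and a lacunary inverse cascade of a different kind is used in \cite{CP}. We obtain the unstable vortex by smoothing a piecewise constant one, as in \cite{CFMS}. The unstable orbit is built by Grenier's method \cite{G} (see \cite{LZ} for unstable manifolds), and the use of two norms to avoid a loss of derivatives follows \cite{BGS,Lin}.

Section \ref{sec:vortex} deals with a single vortex. In Section \ref{sec:setup} we define the data and estimate the vortices which have not yet been triggered. The cascade is established in Section \ref{sec:cascade}, and the theorem is proved in Section \ref{sec:proof}.

\section{Preliminaries and notations}

\subsection{Notation}
We identify $x\in\R^2$ with $z=re^{i\theta}\in\C$, and functions on $\T^2$ with periodic functions. We write $B_R$ for the ball of radius $R$ centered at the origin and $\|\cdot\|_p$ for the norm of $L^p(\R^2)$. Moreover $\nabla^\perp=(-\partial_2,\partial_1)$ and $K(x)=x^\perp/(2\pi|x|^2)$.

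\subsection{The Biot--Savart law}
Splitting the kernel and using H\"older's inequality, we have
\begin{equation}\label{eq:K1}
\|K*g\|_\infty\lesssim\|g\|_{4/3}^{1/2}\|g\|_4^{1/2},
\qquad\text{hence}\qquad
\|K*g\|_\infty\lesssim\|g\|_2^{1/3}\quad\text{if }\|g\|_1+\|g\|_8\lesssim1 .
\end{equation}
If $g$ is radial, then $K*g(x)=K(x)\int_{B_{|x|}}g$. If $\supp g\subset B_R$ and $|x|\ge2R$, the expansion of the logarithm gives
\begin{equation}\label{eq:multipole}
K*g=\frac1{2\pi}\nabla^\perp\Re\Big[\log r\int g-\frac1{\bar z}\int\bar z g-\frac1{2\bar z^2}\int\bar z^2g\Big]+O\big(R^3|x|^{-4}\|g\|_1\big).
\end{equation}

\subsection{Classical facts}
We use the following results for data with zero mean, supported in a fixed compact set and bounded in $L^8$; see \cite{MB,Y,DPL}.
\begin{enumerate}
\item[(a)] For $\nu>0$ the problem \eqref{eq:NS} has a unique global solution, and the $L^q$ norms of its vorticity do not increase. For fixed $\nu$, convergence of the data in $L^8$ implies uniform convergence of the velocities on $[0,T]\times\D$. For $\nu\le1$ the velocities are bounded and locally equicontinuous, and their limits as $\nu\to0$ solve \eqref{eq:E}.
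\item[(b)] Vorticities in $L^1\cap L^\infty$ generate log-Lipschitz velocities. In this class \eqref{eq:E} has a unique global solution, which we call a \emph{Yudovich solution}.
\item[(c)] For a bounded divergence-free drift in $L^\infty_tW^{1,2}_{\rm loc}$, solutions in $L^\infty_tL^2_x$ of the linear transport equation, with or without diffusion, are unique and satisfy the $L^2$ energy inequality.
\end{enumerate}

\section{An unstable vortex}\label{sec:vortex}

Let $\ob$ be smooth, radial and supported in $B_2$, and let $U=K*\ob=\Omega(r)x^\perp$. Fix a radial cut-off $\chi\in C_c^\infty(B_4)$ with $\chi=1$ on $B_3$, and set
\[
Lq:=-U\cdot\nabla q+Bq,\qquad Bq:=-\nabla\ob\cdot K*(\chi q).
\]
On functions supported in $B_3$ this is the linearized Euler operator. The operator $B$ is compact on $L^2$ and bounded from $H^{-1}$ to $L^2$. A quadrupole of moment $\mathsf p\in\C$ placed at the origin generates the velocity
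\begin{equation}\label{eq:Theta}
V_{\mathsf p}:=-\frac1{4\pi}\nabla^\perp\Re\frac{\mathsf p}{\bar z^2},
\qquad\text{and}\qquad
-V_{\mathsf p}\cdot\nabla\ob=\Re(\mathsf p\,\Theta),\quad \Theta:=-\frac{i\,\ob'(r)}{2\pi r^3}e^{2i\theta}.
\end{equation}

\begin{prop}\label{prop:spec}
There are $b\in(0,1/4)$, a smooth radial $\ob$ with zero mean and support in $\{3b<r<2\}$, a number $\lambda\in\C$ with $\gamma:=\Re\lambda>0$, a smooth function $\varphi=f(r)e^{2i\theta}$ supported in $\supp\ob$, and a functional $\Lambda(g)=\int g\,\tilde h(r)e^{-2i\theta}\de x$ with kernel in $C_c^\infty(\R^2)$, such that:
\begin{enumerate}
\item[\rm(i)] $L\varphi=\lambda\varphi$, $\Lambda\circ L=\lambda\Lambda$, $\Lambda(\varphi)=2$, and the spectrum of $L$ on $L^2$ has real part at most $\gamma$;
\item[\rm(ii)] for every real $g\in H^{-1}$ and $t\ge0$,
\begin{equation}\label{eq:dich}
\|e^{tL}g-\Re(e^{\lambda t}\Lambda(g)\varphi)\|_{H^{-1}}\lesssim e^{2\gamma t/3}\|g\|_{H^{-1}};
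\end{equation}
\item[\rm(iii)] $\int\bar z^2\varphi\de x\ne0$ and $\Lambda_0:=\Lambda(\Theta)/2\ne0$.
\end{enumerate}
\end{prop}

Note that $\Lambda$ vanishes on radial functions, that $\Lambda(\Re(c\varphi))=c$, and that $\Lambda(\Re(\mathsf p\Theta))=\Lambda_0\mathsf p$.

\begin{proof}
\step{1}{The profile}
Let $a=3^{-1/2}$, let $d>0$ be small, and put $(r_0,r_1,r_2)=(\sqrt d,a,1)$. Given a smooth probability density $\varrho$ supported in $[-1,1]$, define $\ob$ by $\ob(0)=0$ and
\[
\ob'(r)=\sum_{j=0}^2\frac{J_j}{d}\,\varrho\Big(\frac{r-r_j}d\Big),\qquad J_1=-2,
\]
where $J_0,J_2$ are determined by $\int\ob'\de r=\int r^2\ob'\de r=0$. Then $\ob$ has zero mean and the required support, with $b=\sqrt d/4$. As $d\to0$ we have $J_0\to4/3$ and $J_2\to2/3=2a^2$, while $\Omega$ converges uniformly to $0$, $2/3$, $0$ on the three layers $\{|r-r_j|\le d\}$.

\step{2}{The eigenvalues}
The operator $L$ preserves each angular mode $k$ and vanishes for $k=0$. Negative modes are conjugate to positive ones. For $k\ge1$ it acts on the radial profile as
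\[
f\mapsto-ik\Omega f-\frac{i\,\ob'}{2r}\int_0^\infty G_k(r,s)\chi(s)f(s)\,s\de s,\qquad G_k(r,s):=\Big(\frac{\min(r,s)}{\max(r,s)}\Big)^k .
\]
If $\Re\beta>0$ we can divide by $\beta+ik\Omega$. Hence every generalized eigenfunction with eigenvalue $\beta$ has the form $f=\ob'h/r$ with $h$ smooth. These eigenvalues, with their algebraic multiplicities, are therefore those of $-iA_k$, where
\[
A_kh:=k\Omega h+\frac12\int G_k(\cdot,s)h(s)\ob'(s)\de s\qquad\text{on }L^2(|\ob'|\de r).
\]

Decompose $A_k$ into blocks according to the layers. The diagonal blocks are self-adjoint, since $\ob'$ has a sign on each layer. The block $(j,l)$ with $j\neq l$ has norm at most $\frac12|J_jJ_l|^{1/2}$ times the supremum of $G_k$ between the two layers. Uniformly in $k\ge3$, the eigenvalues of $-iA_k$ thus have real part at most $a^4+o(1)$ as $d\to0$.

For $k=1,2$ we use the variable $y=(r-r_j)/d$ on each layer. Then $A_k$ converges in operator norm on $L^2(\varrho\de y)^3$ as $d\to0$. On functions with zero mean on each layer, the limit is multiplication by real constants. On functions which are constant on each layer, it is the matrix
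\[
\Big(\frac23\Big)\oplus\begin{pmatrix}\frac{2k}3-1&a^{k+2}\\-a^k&\frac13\end{pmatrix}.
\]
The last block is nilpotent for $k=1$ and has eigenvalues $\frac13\pm ia^3$ for $k=2$. Since $a<0.6$, we can fix $d$ so small that $L$ has a simple eigenvalue $\lambda$ close to $a^3-i/3$ in the mode $2$, the conjugate eigenvalue in the mode $-2$, and no other eigenvalue with real part larger than $0.6\gamma$.

\step{3}{Non-degeneracy}
Let $\varphi=r^{-1}\ob'h\,e^{2i\theta}$ be the eigenfunction, and set $\psi(r)=\int G_2(r,s)h(s)\ob'(s)\de s$. The eigenvalue equation reads
\[
h=-\frac{i\psi}{2(\lambda+2i\Omega)},
\]
and we use it to define $h$ for all $r>0$. Since $\psi''+\psi'/r-4\psi/r^2=-4\ob'h/r$, the function $\psi$ is a non-trivial solution of a linear ODE with smooth coefficients on $(0,\infty)$. It cannot vanish on an interval. On the other hand,
\[
\psi=r^2\int s^{-2}h\,\ob'\de s\quad\text{for small }r,\qquad \psi=r^{-2}\int s^2h\,\ob'\de s\quad\text{for large }r,
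\]
so both integrals are non-zero. By the symmetry of $G_2$, the functional with kernel $\chi he^{-2i\theta}$ is a left eigenvector of $L$. As $\lambda$ is simple, it does not vanish on $\varphi$, and we normalize it to obtain $\Lambda$. The two integrals above are non-zero multiples of $\Lambda(\Theta)$ and of $\int\bar z^2\varphi$. This proves (iii).

\step{4}{The semigroup}
The group $S(t)$ generated by $-U\cdot\nabla$ is unitary on $L^2$, and $B$ is compact. Hence $e^{tL}$ has essential growth bound zero, and any faster exponential growth is due to eigenvalues \cite[Sections IV.2 and V.3]{EN}. This gives (i), and \eqref{eq:dich} with $L^2$ in place of $H^{-1}$. The differential of the flow of $U$ grows at most linearly, so $\|S(t)\|_{H^{-1}\to H^{-1}}\lesssim1+t$. We obtain (ii) by applying the projection $g\mapsto g-\Re(\Lambda(g)\varphi)$ to the identity
\[
e^{tL}=S(t)+\int_0^te^{(t-s)L}BS(s)\de s
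\]
and using that $B$ maps $H^{-1}$ into $L^2$.
\end{proof}

From now on the vortex is fixed, and $\An:=\{b\le|x|\le3\}$.

\begin{prop}[The unstable orbit]\label{prop:orbit}
There is a Yudovich solution $W$ on $\R\times\R^2$, supported in $B_3$ for very negative times, such that
\begin{equation}\label{eq:W}
W(t)=\ob+\Re(e^{\lambda t}\varphi)+O(e^{2\gamma t})\quad\text{in }H^3,\text{ as }t\to-\infty.
\end{equation}
For $|\zeta|=1$ let $W^\zeta(t,r,\theta)=W(t,r,\theta+\frac12\arg\zeta)$. Suppose that $\widetilde W$ is a Yudovich solution on $(-\infty,T]$, supported in $B_3$ for very negative times, and that
\[
\|\widetilde W(t)-\ob\|_2=O(e^{\gamma t}),\qquad e^{-\lambda t}\Lambda(\widetilde W(t))\to\zeta\qquad\text{as }t\to-\infty.
\]
Then $\widetilde W=W^\zeta$.
\end{prop}

\begin{proof}
\step{1}{Existence}
Put $\varphi_{10}=\varphi/2$ and $\varphi_{01}=\bar\varphi/2$. For $j+k\ge2$ solve recursively
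\[
(j\lambda+k\bar\lambda-L)\varphi_{jk}=-\sum (K*\varphi_{j'k'})\cdot\nabla\varphi_{j''k''},
\]
where the sum is over non-zero pairs with $(j',k')+(j'',k'')=(j,k)$. This is possible by Proposition \ref{prop:spec}(i). Each $\varphi_{jk}$ has finitely many angular modes, and the formula for $L$ on a single mode shows that it is smooth and supported in $\supp\ob$. The real function
\[
W_m=\ob+\sum_{1\le j+k\le m}e^{(j\lambda+k\bar\lambda)t}\varphi_{jk}
\]
solves the Euler equations up to a smooth error of size $O(e^{(m+1)\gamma t})$.

Let $W_m+Y$ be the exact solution with $Y(t_0)=0$, and let $\|\cdot\|$ be the norm of $H^3\cap L^1$. As long as $\|W_m-\ob\|_{H^4}\le1$ and $\|Y\|\le1$, the usual energy estimate gives
\[
\tfrac{\mathrm d}{\mathrm dt}\|Y\|\le C\|Y\|+C_me^{(m+1)\gamma t},
\]
with $C$ independent of $m$. Fix $m\geq1$ with $(m+1)\gamma>C$. Then $\|Y(t)\|\lesssim e^{(m+1)\gamma t}$ up to a time independent of $t_0$. Letting $t_0\to-\infty$ along a subsequence, we find a solution satisfying \eqref{eq:W}, which we continue by (b). The radial velocities are $O(e^{\gamma t})$, and this gives the claim on the support.

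\step{2}{Uniqueness}
Let $Y=\widetilde W-W^\zeta$ and $\mathcal N(t)=\sup_{s\le t}e^{-\gamma s}\|Y(s)\|_2<\infty$. For very negative times,
\[
\partial_tY-LY=-\dive\big[Y\,K*(\widetilde W-\ob)+(W^\zeta-\ob)\,K*Y\big].
\]
By \eqref{eq:K1}, the right-hand side is $O(e^{4\gamma t/3}\mathcal N(t))$ in $H^{-1}$. We apply Duhamel's formula from a time $t_0$ and let $t_0\to-\infty$. The initial term disappears by \eqref{eq:dich}, because $e^{-\lambda t_0}\Lambda(Y(t_0))\to0$. Hence $\|Y(t)\|_{H^{-1}}\lesssim e^{4\gamma t/3}\mathcal N(t)$. The $L^2$ estimate for
\[
\partial_tY+(K*\widetilde W)\cdot\nabla Y=BY-(K*Y)\cdot\nabla(W^\zeta-\ob)
\]
now gives $\mathcal N(t)\lesssim e^{\gamma t/3}\mathcal N(t)$. So $Y$ vanishes for very negative times, and then for all times by (b).
\end{proof}

We introduce the quadrupole moment of the orbit and its Laplace transform:
\begin{equation}\label{eq:H}
Q(t):=\int\bar z^2W(t,x)\de x,\qquad H(\beta):=\Lambda_0\int_\R e^{-\beta t}Q(t)\de t .
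\end{equation}
The quadrupole moment of $W^\zeta$ is $\zeta Q$.

\begin{lem}\label{lem:H}
We have $H(\lambda/M)\ne0$ for all but countably many $M>1$.
\end{lem}

\begin{proof}
The velocity of $W$ is bounded, so its support grows at most linearly and $|Q(t)|\lesssim(1+t)^2$ for $t\ge0$. By \eqref{eq:W} and Proposition \ref{prop:spec}(iii), $e^{-\lambda t}Q(t)$ has a non-zero limit as $t\to-\infty$. Thus $H$ is holomorphic in the strip $0<\Re\beta<\gamma$. It is not identically zero, by the injectivity of the Fourier transform.
\end{proof}

\section{Setup of the vanishing viscosity scheme}\label{sec:setup}

\subsection{The initial data}
We fix $M\ge100$ such that
\begin{equation}\label{eq:M}
C_0/M\le\gamma/28,\qquad H_*:=H(\lambda/M)\neq0 .
\end{equation}
Here $C_0$ is the constant in \eqref{eq:Zode} below, which depends only on the vortex. Set
\[
\e_n:=e^{-\sqrt n},\qquad \ell_n:=\prod_{k<n}\e_k,\qquad h_n:=7\sqrt n/\gamma .
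\]
Given a large integer $n_0$, let $\mathcal C$ be the set of complex sequences $c=(c_n)_{n\ge n_0}$ with $|c_n|\le1$. With the product topology it is a compact metric space. For $c\in\mathcal C$ we take $\omega_0=\omega^{\rm b}_0+\omega_0^\sharp$, where
\begin{equation}\label{eq:datum}
\omega_0^\sharp(x):=\sum_{n\ge n_0}M^n\big(\ob+\e_n^5\Re(c_n\varphi)\big)(x/\ell_n).
\end{equation}
The terms have zero mean and disjoint supports, and $\log(1/\ell_n)$ is comparable to $n^{3/2}$. For $n_0$ large, $\omega_0^\sharp$ is therefore supported in $B_\delta$ and satisfies \eqref{eq:size}. It depends continuously on $c$ in every $L^q$ with $q<\infty$.

In what follows $n_0$ is always taken large enough. Implicit constants may depend on the vortex, on $M$ and on $\omega^{\rm b}_0$, but not on $n_0$, $c$, or the indices $n,N$ below.

\subsection{Levels and frames}
Let $u=u^\nu$ be the velocity of the solution of \eqref{eq:NS}. The \emph{level} $\omega_n$ is the solution on $\R^2$ of the linear equation
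\[
\partial_t\omega_n+u\cdot\nabla\omega_n=\nu\Delta\omega_n
\]
whose datum is the $n$-th term of \eqref{eq:datum}. We put
\[
\omega_{\ge n}:=\sum_{k\ge n}\omega_k,\qquad u_{<n}:=u-K*\omega_{\ge n},\qquad \dot x_n=u_{<n}(t,x_n),\quad x_n(0)=0 .
\]
The fields $u_{<n}$ are uniformly bounded. The curve $x_n$ is unique, because for fixed $\nu$ the vorticities involved are $O(t^{-1/4})$ in $L^\infty$.

\emph{Frame $n$} is the change of variables which takes a vorticity $\omega$ to $M^{-n}\omega(M^{-n}t,x_n+\ell_nx)$. Quantities belonging to different frames are always compared at the same physical time. Let $w_n$ and $g_n$ denote $\omega_n$ and $\omega_{\ge n}$ in frame $n$. Both solve
\begin{equation}\label{eq:frame}
\partial_tg+v_n\cdot\nabla g=\mu_n\Delta g,\qquad v_n=K*g_n+F_n,
\end{equation}
where
\[
\mu_n=\frac{\nu}{M^n\ell_n^2},\qquad F_n(x)=\frac{u_{<n}(x_n+\ell_nx)-u_{<n}(x_n)}{M^n\ell_n}.
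\]
Since $L^q$ norms do not increase, for $1\le q\le8$ and all times we have
\begin{equation}\label{eq:crude}
\|w_n\|_\infty+\|g_n\|_q\lesssim1,\qquad\|g_n-w_n\|_q\lesssim\e_n^{2/q},\qquad\|K*(g_n-w_n)\|_\infty\lesssim\e_n .
\end{equation}
The center of frame $n+1$, seen in frame $n$, is $\xi_n=(x_{n+1}-x_n)/\ell_n$. It satisfies
\begin{equation}\label{eq:xi}
\dot\xi_n=(K*w_n+F_n)(\xi_n),\qquad\xi_n(0)=0 .
\end{equation}
The quantity we shall follow is the \emph{effective seed} of level $n$,
\begin{equation}\label{eq:alpha}
\alpha_n=\alpha_n(\nu,c):=e^{-\lambda\sigma_n}\Lambda(w_n(\sigma_n)),\qquad\sigma_n:=2\sqrt n/\gamma .
\end{equation}

\subsection{The viscosity. Confinement}
Until the end of Section \ref{sec:cascade} we fix $N\ge2n_0$ and take
\[
\nu=\nu_N:=M^N\ell_N^2\e_N,\qquad\text{so that}\qquad\mu_n\le\mu_N=\e_N\quad\text{for }n_0\le n\le N.
\]
We merge the levels beyond $N$ with level $N$: that is, we redefine $w_N:=g_N$, also in \eqref{eq:alpha}. The bounds \eqref{eq:crude} remain true, except that $w_N$ is now uniformly bounded only up to a term of size $O(\e_N)$ in $L^2$.

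Let $\bar w_n$ be the solution of the heat equation with diffusivity $\mu_n$ whose datum is the radial part of $w_n(0)$. For $n<N$ this datum is $\ob$. The function $q_n:=w_n-\bar w_n$ solves
\begin{equation}\label{eq:q}
\partial_tq_n+v_n\cdot\nabla q_n-\mu_n\Delta q_n=-(v_n-K*\bar w_n)\cdot\nabla\bar w_n .
\end{equation}

A quantity is \emph{negligible} if it is $O(\exp(-c'\e_N^{-1/3}))$ for some constant $c'>0$. This property is preserved by fixed positive powers. It is also preserved by multiplication by fixed powers of $M^N$ and $\ell_N^{-1}$, and hence by changes of frame. A function $g$ is \emph{confined} to a set $S$ if
\[
\int_{S^c}(1+|x|^2)|g|\de x+\|g\|_{L^4(S^c)}\quad\text{is negligible.}
\]
In that case the part of $g$ outside $S$ generates a negligible velocity, by \eqref{eq:K1}.

Only times $t\le N$ will be relevant for confinement. For such times the heat kernel shows that $\bar w_N$ is confined to $B_3$, and that $\bar w_n$ and $\nabla\bar w_n$ are confined to $\An$ if $n<N$. Since $\bar w_n$ is radial with zero mean, $K*\bar w_n$ is negligible outside $B_3$.

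\begin{lem}\label{lem:tail}
Let $g$ be $w_n$ or $g_n$, let $T\le N$, and let $R\colon[0,T]\to[2b,\infty)$ be absolutely continuous. Denote by $v^r$ the radial component of $v_n$.
\begin{enumerate}
\item[\rm(i)] If $g(0)=0$ for $|x|>R(0)$, and $v^r\le\dot R$ for $R\le|x|\le R+b$, then $g(t)$ is confined to $\{|x|\le R(t)+b\}$.
\item[\rm(ii)] If $g(0)=0$ for $|x|<R(0)$, and $v^r\ge\dot R$ for $R-b\le|x|\le R$, then $g(t)$ is confined to $\{|x|\ge R(t)-b\}$.
\end{enumerate}
In particular, if $\int_0^T\sup_{\An}|v^r|\de t\le b$, then $w_n$ is confined to $\An$ for $n<N$, and to $B_3$ for $n=N$.
\end{lem}

\begin{proof}
Let $\vartheta$ be smooth and non-decreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Set $\Phi=k\,\vartheta(\pm(|x|-R(t))/b)$ with $k=\e_N^{-1/3}$, taking the sign $+$ in case (i) and $-$ in case (ii). Then $(\partial_t+v_n\cdot\nabla)\Phi\le0$, so
\[
\frac{\mathrm d}{\mathrm dt}\int|g|e^\Phi\le\mu_n\int|g|\,\Delta e^\Phi\lesssim\mu_nk^2\int|g|e^\Phi .
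\]
Since $\mu_nk^2T\le1$, the $L^1$ norm of $g$ on $\{\Phi=k\}$ is $O(e^{-k})$. We conclude by interpolation with $\|g\|_8\lesssim1$ and $\int|x|^4|g|\lesssim\ell_N^{-5}$. The last bound follows from $|v_n|\lesssim\ell_N^{-1}$.
\end{proof}

All the physical times considered below are at most $t_{\max}:=M^{-n_0}h_{n_0}$, which is small. For such times the background field $u^{\rm b}:=u_{<n_0}$ satisfies
\begin{equation}\label{eq:bg}
|u^{\rm b}(x)-u^{\rm b}(y)|\lesssim|x-y|\log\frac1{|x-y|}+\text{negligible},\qquad x,y\in B_{1/8}.
\end{equation}
On $\R^2$, indeed, $u^{\rm b}$ is generated by the solution of the linear equation with datum $\omega_0^{\rm b}$, which is bounded in $L^1\cap L^\infty$. On $\T^2$ there is the additional term $(K_{\T^2}-K)*\omega_{\ge n_0}$, where $K_{\T^2}$ is the periodic kernel. The difference of the kernels is smooth on $B_{1/4}$, so the part of $\omega_{\ge n_0}$ in $B_{1/8}$ gives a Lipschitz contribution. Since $u$ is bounded and $t_{\max}$ is small, the proof of Lemma \ref{lem:tail} shows that the remaining part has negligible $L^1$ norm. This part and its periodization are bounded in $L^8$, so its contribution is negligible.

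\subsection{The outer levels}
We measure the strain exerted on level $n$ by
\[
Z_n:=M^{-n/2}+\sum_{n_0\le j<n}M^{j-n}y_j,\qquad y_j:=\|q_j\|_{4/3}+\|q_j\|_4,
\]
and the action of the levels $k\geq n$ on the outer ones by
\[
m_n:=\sup_{|x|\ge6}|K*g_n|.
\]
Since $y_j(0)\lesssim|c_j|\e_j^5$ and $\e_j/\e_n\le e^{(n-j)/\sqrt n}$, we have $Z_n(0)\lesssim\e_n^5$.

\begin{lem}\label{lem:outer}
Let $n_0\le n\le N$. In frame $n$, for $0\le t\le h_n$, we have
\begin{gather}
|F_n(x)-F_n(y)|\lesssim Z_n\,(|x-y|+\e_n)\qquad\text{for }x,y\in B_n,\label{eq:F}\\
Z_n(t)\le\e_n^{1/2},\qquad Z_n(t)\lesssim e^{\gamma t/2}Z_n(0)+\e_n\int_0^te^{\gamma(t-s)/2}m_n(s)\de s.\label{eq:Z}
\end{gather}
Moreover, during this time every $w_j$ with $n_0\le j<n$ is confined to $\An$, and $|\xi_j|\le b/4$. The constant in \eqref{eq:F} depends only on the vortex.
\end{lem}

\begin{proof}
\step{1}{The last assertion on $w_j$ and $\xi_j$ implies \eqref{eq:F}}
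The ball $x_n+\ell_nB_n$ is contained in $x_j+\ell_jB_{b/2}$ for every $j<n$. On $B_{b/2}$ the field $K*w_j$ agrees, up to a negligible error, with $K*(q_j\mathbf 1_{\An})$, whose gradient is $O(y_j)$. In frame $n$ this gradient becomes $O(M^{j-n}y_j)$. By \eqref{eq:bg}, the background contributes $O(M^{-n}n^{3/2}(|x-y|+\e_n))$. This term and the negligible errors are absorbed by the term $M^{-n/2}$ in $Z_n$. In particular, the lemma holds for $n=n_0$.

\step{2}{Induction}
Let $n>n_0$, and assume the lemma for smaller indices. It can be used on the present time interval, because $M^{-j}h_j$ is decreasing. Put $m=\|K*g_n\|_\infty\lesssim1$. We claim that, for $j<n$,
\begin{equation}\label{eq:vj}
\sup_{\An}|v_j-K*\bar w_j|\le CM^{n-j}(Z_n+\e_nm),
\end{equation}
with $C$ depending only on the vortex. Indeed, $|F_j|+|K*q_j|\le C(Z_j+y_j)$ on $\An$, and $Z_j+y_j\le M^{n-j}Z_n$. For $j<i<n$, the annulus of level $j$ is far outside that of level $i$. Hence $\bar w_i$ gives a negligible contribution, while $q_i$ contributes at most $CM^{i-j}y_i$. Finally, $g_n$ contributes at most $M^{n-j}(\ell_n/\ell_j)m$, and $\ell_n/\ell_j\le2\e_n$.

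By \eqref{eq:q} and \eqref{eq:vj}, in the time of frame $n$ we have $\dot y_j\le C(Z_n+\e_nm)$. Summing over $j$,
\begin{equation}\label{eq:Zode}
\dot Z_n\le\frac{C_0}M(Z_n+\e_nm).
\end{equation}
By \eqref{eq:M} this gives $Z_n\lesssim\e_ne^{\gamma h_n/28}=\e_n^{3/4}$, and the first bound in \eqref{eq:Z} follows. Now \eqref{eq:vj} and Lemma \ref{lem:tail} show that $w_{n-1}$ is confined to $\An$. By \eqref{eq:xi}, $|\dot\xi_{n-1}|\lesssim Z_n$ as long as $|\xi_{n-1}|\le b/2$, and so $|\xi_{n-1}|\le b/4$. In frame $n$, all the outer annuli therefore lie in $\{|x|\ge6\}$. Consequently \eqref{eq:vj} and \eqref{eq:Zode} hold with $m_n$ in place of $m$, which proves the second bound in \eqref{eq:Z}.
\end{proof}

\section{The cascade}\label{sec:cascade}

In this section we assume that
\begin{equation}\label{eq:c}
|c_N|=1,\qquad c_k=0\quad\text{for all }k>N/2\text{ with }k\ne N .
\end{equation}
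When $\alpha_n\ne0$ we write
\[
\alpha_n=\zeta_ne^{-\lambda\tau_n},\qquad|\zeta_n|=1,\quad\tau_n\in\R .
\]
Thus $\tau_n$ is the time, in frame $n$, at which level $n$ is expected to break up. The predicted values of the effective seeds are
\begin{equation}\label{eq:hat}
\hat\alpha_N:=c_N\e_N^5,\qquad\hat\alpha_n:=\e_n^4H_*\,\zeta_{n+1}e^{-\lambda\tau_{n+1}/M}\quad(n<N).
\end{equation}
We also set
\[
D_n(t):=\|g_n(t)-\bar w_n(t)\|_2\lesssim1,\qquad Q_n(t):=\int\bar z^2g_n(t,x)\de x .
\]

\begin{prop}\label{prop:cascade}
There are constants $C_1,T_1,\eta>0$ such that, if $n_0$ is large enough, the following statements hold for all $N\ge2n_0$, all $c$ satisfying \eqref{eq:c}, and $n_0\le n\le N$:
\begin{enumerate}
\item[\rm(i)] $|\alpha_n-\hat\alpha_n|\le\frac12|\hat\alpha_n|$ and $\e_n^6\le|\alpha_n|\le\e_n^3$;
\item[\rm(ii)] $D_n(t)\le C_1e^{\gamma(t-\tau_n)/7}$ for all $t\ge0$;
\item[\rm(iii)] $|Q_n(\tau_n+t)-\zeta_nQ(t)|\le\eta$ for $|t|\le T_1$.
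\end{enumerate}
\end{prop}

\begin{proof}
We argue by downward induction on $n$. Let either $n=N$, or $n<N$ and (i)--(iii) hold for $n+1$. We work in frame $n$, and drop the index $n$ from $\e,\mu,q,\bar w,v,F,Z,\xi$. Put
\[
A:=|\hat\alpha_n|,\qquad E(t):=Ae^{\gamma t},\qquad\kappa:=\e^{1/10}.
\]
If $n<N$, then $A=\e^4|H_*||\alpha_{n+1}|^{1/M}$, so $\e^{9/2}\le A\lesssim\e^4$. If $n=N$, then $A=\e^5$, and $Z(0)\lesssim M^{-N/2}$ by \eqref{eq:c}. In both cases
\begin{equation}\label{eq:init}
\|q(0)\|_2\lesssim A,\qquad Z(0)\lesssim\e^{1/2}A .
\end{equation}

The constants are chosen in the following order: a large $C_*$, then $C_1$, then $T_1$, then $\eta$, and finally $n_0$. Implicit constants do not depend on $C_*,C_1,T_1,\eta$. Since $n_0$ comes last, a positive power of $\e$ absorbs all these constants and any power of $n$.

\step{1}{The bootstrap assumption}
Define $\bar t$ by $E(\bar t)=C_*^{-4}$, and note that $\sigma_n\le\bar t\le h_n$. Let $t_*\le\bar t$ be the largest time such that
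\begin{equation}\label{eq:boot}
\|q(t)\|_2+Z(t)\le C_*E(t)\qquad\text{on }[0,t_*].
\end{equation}
In Steps 1--3 we work on this interval. By \eqref{eq:K1}, \eqref{eq:crude} and Lemma \ref{lem:outer}, the radial component of $v$ on $\An$ is $O((C_*E)^{1/3}+\e^{1/2})$. Its time integral is $O(C_*^{-1}+\e^{1/2}\sqrt n)$. For $C_*$ large, Lemma \ref{lem:tail} shows that $w_n$ and $q$ are confined to $\An$ if $n<N$, and to $B_3$ if $n=N$.

Let $n<N$. On $B_{b/2}$, the field $K*w_n$ is then the sum of a negligible term and of a field with $C^1$ norm $O(\|q\|_2)$. By \eqref{eq:xi} and \eqref{eq:F},
\begin{equation}\label{eq:xib}
|\xi|\lesssim C_*E\le C_*^{-3},\qquad\text{and in particular}\qquad|\xi|\le b/4 .
\end{equation}
Since $M\e F_{n+1}(x)$ is the increment of $K*w_n+F$ between $\xi$ and $\xi+\e x$, we also get
\begin{equation}\label{eq:Fin}
|F_{n+1}(Mt,x)|\lesssim C_*E(t)(1+|x|)\qquad\text{for }|x|\le n .
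\end{equation}

\step{2}{The field of the inner levels}
Let $V:=K*(g_n-w_n)$. If $n=N$ then $V=0$, and we set $\mathsf p=0$. Suppose that $n<N$, write $\tau=\tau_{n+1}$, and set
\[
\mathsf p(t):=M\e^4Q_{n+1}(Mt).
\]

We first work in frame $n+1$, at times $s\le Mt_*$. On $B_n$ the radial component of $v_{n+1}$ is bounded by a multiple of
\[
D_{n+1}(s)^{1/3}+C_*E(s/M)(1+|x|).
\]
The time integral of $C_*E$ is bounded. By (ii), Gr\"onwall's lemma and Lemma \ref{lem:tail}(i), $g_{n+1}(s)$ is confined to a ball of radius
\begin{equation}\label{eq:radius}
C(C_1)\big(1+(s-\tau)_+\big).
\end{equation}
This radius is smaller than $n$, because $s\lesssim\sqrt n$. As radial functions have no quadrupole moment, it follows that
\[
|Q_{n+1}(\tau+s)|\le C(C_1)
\begin{cases}
e^{\gamma s/7}&\text{if }s\le0,\\
(1+s)^2&\text{if }s\ge0,
\end{cases}
\qquad -\tau\le s\le Mt_*-\tau .
\]
The function $Q$ satisfies bounds of the same form, and these bounds are integrable against $e^{-\gamma s/M}$. Using (iii), we can therefore choose $T_1$ large and then $\eta$ small so that
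\begin{equation}\label{eq:laplace}
\int_{-\tau}^{Mt_*-\tau}e^{-\gamma s/M}|Q_{n+1}(\tau+s)-\zeta_{n+1}Q(s)|\de s+\int_{|s|\ge T_1}e^{-\gamma s/M}|Q(s)|\de s\le\frac{|H_*|}{4|\Lambda_0|}.
\end{equation}
After a change of variables this gives
\begin{equation}\label{eq:p}
\int_0^{t_*}e^{-\gamma t}|\mathsf p(t)|\de t\lesssim A,
\end{equation}
with a constant which does not depend on $C_1$. We also have $|\mathsf p|\lesssim\e^4n^2$.

The function $g_{n+1}$ has zero mean. Its first moment $P=\int x\,g_{n+1}$ vanishes initially, and $\dot P=\int F_{n+1}g_{n+1}$ because $K$ is odd. Hence $|P(Mt)|\lesssim nC_*E(t)$ by \eqref{eq:Fin}. Now
\[
(g_n-w_n)(t,x)=Mg_{n+1}\big(Mt,(x-\xi)/\e\big),
\]
and we apply \eqref{eq:multipole} around the point $\xi$. Moving the quadrupole from $\xi$ to the origin costs $O(|\mathsf p||\xi|)$. By \eqref{eq:xib} and $A\ge\e^{9/2}$, we obtain
\begin{equation}\label{eq:V}
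|V-V_{\mathsf p}|\lesssim\e^3|P|+|\mathsf p||\xi|+\e^5n^3\lesssim\kappa E\qquad\text{for }|x|\ge b .
\end{equation}
The estimates \eqref{eq:p} and $|V-V_{\mathsf p}|\lesssim\kappa E$ are trivially true for $n=N$.

\step{3}{Closing the bootstrap}
By confinement and \eqref{eq:V}, $m_n\lesssim C_*E+|\mathsf p|$. Then \eqref{eq:Z}, \eqref{eq:init} and \eqref{eq:p} yield
\begin{equation}\label{eq:Zsmall}
Z\le\kappa E .
\end{equation}
Let $\rho=\bar w-\ob$. We claim that \eqref{eq:q} can be written as
\begin{equation}\label{eq:q2}
\begin{gathered}
\partial_tq+v\cdot\nabla q-\mu\Delta q=Bq+\Re(\mathsf p\Theta)+f_1+\dive f_2,\\
\|f_1\|_2\lesssim\kappa(E+|\mathsf p|),\qquad\|f_2\|_2\lesssim\kappa\sqrt\mu\,E .
\end{gathered}
\end{equation}
Indeed, the right-hand side of \eqref{eq:q} is $-(K*q+F+V)\cdot\nabla(\ob+\rho)$. By \eqref{eq:Theta}, \eqref{eq:F}, \eqref{eq:V} and \eqref{eq:Zsmall}, the part containing $\ob$ equals $Bq+\Re(\mathsf p\Theta)$ up to $O(\kappa E)$ in $L^2$. For the part containing $\rho$ there are two cases.
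\begin{itemize}
\item If $n<N$, then $|\nabla\rho|\lesssim\mu t\lesssim\e\sqrt n$ and $\nabla\rho$ is confined to $\An$. We include this part in $f_1$, and take $f_2=0$.
\item If $n=N$, we take $f_2=-\rho\,(K*q+F)$. Here $\|\rho\|_3\lesssim\mu t+\e^{2/3}\lesssim\e^{2/3}$, the function $\rho$ is confined to $B_3$, and $\|K*q+F\|_{L^6(B_3)}\lesssim C_*E$. The bound on $f_2$ follows, because $\mu=\e$.
\end{itemize}

The energy estimate for \eqref{eq:q2} is
\begin{equation}\label{eq:energy}
\frac{\mathrm d}{\mathrm dt}\|q\|_2^2+\mu\|\nabla q\|_2^2\lesssim\big(\|q\|_{H^{-1}}+|\mathsf p|+\kappa E\big)\|q\|_2+\kappa^2E^2 .
\end{equation}
With \eqref{eq:boot} and \eqref{eq:p} it gives $\mu\int_0^t\|\nabla q\|_2^2\lesssim C_*^2E(t)^2$. By the Cauchy--Schwarz inequality on unit time intervals,
\[
\int_0^{t_*}e^{-\gamma s}\mu\|\nabla q\|_2\de s\lesssim C_*\sqrt{\mu n}\,A\le\kappa A .
\]
Moreover $\|\rho\|_2\lesssim\e\sqrt n$, so that \eqref{eq:K1} gives $|v-U|\lesssim(C_*E)^{1/3}+\e^{1/4}$ on $B_3$. We can now rewrite \eqref{eq:q2} as
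\begin{equation}\label{eq:q3}
\partial_tq=Lq+\Re(\mathsf p\Theta)+\mathcal R,\qquad\mathcal R:=f_1+\dive\big(f_2-(v-U)q+\mu\nabla q\big),
\end{equation}
where
\begin{equation}\label{eq:R}
\int_0^te^{-\gamma s}\|\mathcal R\|_{H^{-1}}\de s\lesssim A\big(\kappa\sqrt n+C_*^{4/3}E(t)^{1/3}\big)\lesssim A .
\end{equation}
Duhamel's formula, together with \eqref{eq:dich}, \eqref{eq:init} and \eqref{eq:p}, gives $\|q\|_{H^{-1}}\lesssim E$. Inserting this bound into \eqref{eq:energy}, we find $\|q\|_2\lesssim E$, with a constant independent of $C_*$. For $C_*$ large, this and \eqref{eq:Zsmall} improve \eqref{eq:boot}. We fix such a $C_*$ and conclude that $t_*=\bar t$.

\step{4}{Proof of {\rm(i)} and {\rm(ii)}}
Applying $\Lambda$ to \eqref{eq:q3} and using \eqref{eq:R}, for $t\le\bar t$ we get
\begin{equation}\label{eq:amp}
e^{-\lambda t}\Lambda(q(t))=c_n\e^5+\Lambda_0\int_0^te^{-\lambda s}\mathsf p(s)\de s+O\Big(A\big(\kappa\sqrt n+C_*^{4/3}E(t)^{1/3}\big)\Big).
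\end{equation}
At $t=\sigma_n$ the left-hand side is $\alpha_n$, and $E(\sigma_n)\lesssim\e^2$. This proves the first inequality in (i) when $n=N$. If $n<N$, then $\e^5\le\kappa A$ and
\[
\Lambda_0\int_0^{\sigma_n}e^{-\lambda s}\mathsf p(s)\de s=\e^4e^{-\lambda\tau/M}\Lambda_0\int_{-\tau}^{M\sigma_n-\tau}e^{-\lambda s/M}Q_{n+1}(\tau+s)\de s .
\]
By (i) for $n+1$, the last interval of integration contains $[-T_1,T_1]$. By \eqref{eq:H} and \eqref{eq:laplace}, this expression differs from $\hat\alpha_n$ by at most $A/4$. The first inequality in (i) follows, and the second is a consequence of the bounds on $A$.

Since $|\mathsf p|\lesssim\e^4n^2$, the part of the integral in \eqref{eq:amp} beyond $\sigma_n$ is $O(\kappa A)$. Hence
\begin{equation}\label{eq:linear}
\|q(t)\|_2\lesssim e^{\gamma(t-\tau_n)},\qquad\big|e^{-\lambda(t-\tau_n)}\Lambda(q(t))-\zeta_n\big|\lesssim\kappa\sqrt n+C_*^{4/3}e^{\gamma(t-\tau_n)/3}.
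\end{equation}
The first bound holds on $[0,\bar t]$ and the second on $[\sigma_n,\bar t]$. Note that
\[
\tfrac12C_*^{-4}\le e^{\gamma(\bar t-\tau_n)}\le1 .
\]
For $t\le\bar t$, (ii) follows from \eqref{eq:linear} and from $\|g_n-w_n\|_2\lesssim\e\le e^{-\gamma\tau_n/7}$. For $t\ge\bar t$ it follows from $D_n\lesssim1$. The resulting constant depends on $C_*$, but not on the constants in the induction hypothesis. We take it as $C_1$.

\step{5}{Proof of {\rm(iii)}}
All the constants except $n_0$ are now fixed. If no choice of $n_0$ worked, there would be a sequence of instances, with $n\to\infty$, in which Steps 1--4 apply and (iii) fails. We may assume that $\zeta_n\to\zeta$. Consider
\[
g_n(\tau_n+t),\qquad-\tau_n\le t\le T_1 .
\]
By (i), $\tau_n-\sigma_n\to\infty$ and $\tau_n+T_1\le h_n$. These functions solve \eqref{eq:frame}, where $\mu_n\to0$ and, by Lemma \ref{lem:outer}, $|F_n|\lesssim\e_n^{1/2}(1+|x|)$ on $B_n$. By (ii) and the argument leading to \eqref{eq:radius}, they are confined to a fixed ball. They are bounded in $L^1\cap L^8$, and they are bounded in $L^\infty$ up to a term which vanishes in $L^2$.

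A subsequence therefore converges weakly in $L^2$, locally uniformly in time, and the velocities converge locally uniformly. The limit $\widetilde W$ is a Yudovich solution on $(-\infty,T_1]$. We have $g_n-q_n\to\ob$ in $L^2$. By Step 1 and \eqref{eq:linear}, $\widetilde W$ satisfies the assumptions of Proposition \ref{prop:orbit}, and so $\widetilde W=W^\zeta$. By confinement, $Q_n(\tau_n+t)\to\zeta Q(t)$ uniformly for $|t|\le T_1$. This is a contradiction.
\end{proof}

\section{Proof of the Non-selection Theorem}\label{sec:proof}

We fix $n_0$ so large that all the previous statements hold. The next lemma shows that the effective seeds can be read off the limiting velocity. It rests on the uniqueness theory for the linear equation.

\begin{lem}\label{lem:cont}
Let $n\ge n_0$.
\begin{enumerate}
\item[\rm(i)] For fixed $N\ge\max(n,2n_0)$, the map $c\mapsto\alpha_n(\nu_N,c)$ is continuous on $\mathcal C$.
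\item[\rm(ii)] Let $N_k\to\infty$ and $c^k\to c$. Assume that the corresponding velocities converge locally uniformly to $u$ on $[0,M^{-n}\sigma_n]\times\D$. Then $\alpha_n(\nu_{N_k},c^k)$ converges to a number which depends only on $u$ and $c$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (i), let $c^k\to c$; the velocities then converge by (a). In both cases, $\omega_n$ and $\omega_{\ge n}$ are bounded in $L^1\cap L^8$ and weakly equicontinuous in time. By (c), they converge weakly, uniformly in time, to the unique solutions of the limiting linear equations. Hence $u_{<n}$ converges locally uniformly to a field determined by the limiting velocity and by $c$.

This field has a unique integral curve starting at the origin. For positive viscosity we have already observed this. In case (ii), the field is log-Lipschitz on $B_{1/8}$, by \eqref{eq:bg} and because the finitely many levels $j<n$ are bounded; the curve stays in this ball since $t_{\max}$ is small. It follows that $x_n$ converges, and we can pass to the limit in \eqref{eq:alpha}.
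\end{proof}

\begin{proof}[Proof of the Non-selection Theorem]
\step{1}{Every phase can be reached}
Fix $N\ge2n_0$ and the coefficients $c_k$, $k\ne N$, as in \eqref{eq:c}. Let $c_N$ run over the unit circle. By Lemma \ref{lem:cont}(i) and Proposition \ref{prop:cascade}(i), for $n_0\le n\le N$ the numbers $\alpha_n$ and $\hat\alpha_n$ describe closed curves in $\C\setminus\{0\}$ with the same winding number. For $\hat\alpha_N$ this number is $1$. For $n<N$ we have
\[
\hat\alpha_n=\e_n^4H_*\,\alpha_{n+1}\exp\big(\lambda(1-M^{-1})\tau_{n+1}\big),
\]
and $\tau_{n+1}$ is a continuous real function on the circle. So $\hat\alpha_n$ has the same winding number as $\alpha_{n+1}$. All the winding numbers are therefore equal to $1$. In particular, $\alpha_n/|\alpha_n|$ takes every value in the unit circle.

\step{2}{Choice of the datum}
Given $n\ge n_0$, an integer $k\ge2n$ and a non-empty open arc $I$ of the unit circle, let $\mathcal U_{n,k,I}$ be the set of all $c\in\mathcal C$ such that, for some $N\ge k$,
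\[
\e_n^7<|\alpha_n(\nu_N,c)|<1,\qquad\frac{\alpha_n(\nu_N,c)}{|\alpha_n(\nu_N,c)|}\in I .
\]
This set is open by Lemma \ref{lem:cont}(i). It is also dense. Indeed, any finite list of prescribed coordinates is compatible with \eqref{eq:c} when $N$ is large, and Step 1 then provides a suitable $c_N$. By Baire's theorem, there is $c\in\mathcal C$ which belongs to $\mathcal U_{n,k,I}$ for all $n$, all $k$, and all arcs with rational angles as endpoints. We define $\omega_0^\sharp$ by \eqref{eq:datum} with this $c$.

\step{3}{The limit points}
Let $T>0$, and choose $n\geq n_0$ with $M^{-n}\sigma_n\le T$. For every $\zeta$ in the unit circle, Step 2 gives a sequence $N_k\to\infty$ such that $\alpha_n(\nu_{N_k},c)$ converges to a positive multiple of $\zeta$. Note that $\nu_{N_k}\to0$. By (a), a subsequence of $u^{\nu_{N_k}}$ converges locally uniformly on $[0,T]\times\D$ to a solution $u_\zeta$ of \eqref{eq:E}. By Lemma \ref{lem:cont}(ii), $u_\zeta$ determines $\zeta$. The solutions $u_\zeta$ are therefore pairwise distinct.
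\end{proof}

\begin{remark}[Symmetry breaking]
Take $\omega_0^{\rm b}=0$ and $c=0$. The datum is then radial, with compactly supported velocity, and it is a steady solution of \eqref{eq:E}. For this solution all the effective seeds vanish. Now let $c^N$ have $N$-th coordinate $1$ and all other coordinates $0$, so that $c^N\to0$. By Proposition \ref{prop:cascade}(i) and Lemma \ref{lem:cont}(ii), any limit of the solutions associated with $(\nu_N,c^N)$ has non-zero effective seeds. It is thus a second Lagrangian solution starting from the same radial vortex. This is the phenomenon found in \cite{V}, here without a force.
\end{remark}

\begin{remark}[No anomalous dissipation]
In our examples $\|\omega^\nu(t)\|_{L^2}\le\|\omega_0\|_{L^2}$, so the energy dissipated up to time $T$ is $O(\nu T)$. Moreover, on $\T^2$ the theorem of \cite{BCC} applies to the linear transport equation drifted by any one of the fields $u_\zeta$. The failure of selection is due entirely to the coupling between the vorticity and the velocity.
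\end{remark}

\end{document}
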